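\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\rm d}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dist}{\mathfrak d}
\renewcommand{\div}{{\rm div}\,}
\newcommand{\curl}{{\rm curl}\,}

\begin{document}

\title{\textsc{\Large Layered solutions and the sharp interface limit for the non-homogeneous incompressible Euler equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
The two-fluid Euler system is meant to describe a single ideal fluid whose density changes across a very thin layer. The classical theory cannot justify this picture, because the existence time it provides vanishes with the thickness $\veps$ of the layer.

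We justify it for analytic interfaces, in any dimension $d\geq2$, for any compact interface and any finite density ratio. The smooth solutions exist on a time interval independent of $\veps$, and the layer stays within $O(\veps)$ of the two-fluid interface. This follows from an existence and stability theorem for data which are analytic along the level sets of the density and only bounded and measurable across them. The proof uses only derivatives along those level sets, and replaces the vorticity by the curl of the momentum.
}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q31 (primary); 76B70, 76B47, 35A10 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize variable density; two-fluid problem; vortex sheets; sharp stratification; tangential regularity.}

\section{Introduction}

An ideal incompressible fluid with density $\rho$, velocity $u$ and pressure $\Pi$, placed in a potential $G$, obeys
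\begin{equation}\label{eq:E}
\left\{\begin{array}{l}
\p_t\rho+u\cdot\nabla\rho=0\\[.5ex]
\rho\,(\p_tu+u\cdot\nabla u)+\nabla\Pi=-\rho\,\nabla G\\[.5ex]
\div u=0\,.
\end{array}\right.
\end{equation}
The fluid fills a connected open subset $\Omega$ of $\T^k\times\R^{d-k}$, where $d\geq2$ and $0\leq k\leq d$. The function $G$ is real-analytic on $\Omega$; it may be zero, or the potential of gravity.

Let $\mc G$ be the space of gradients belonging to $L^2(\Omega)$, and $L^2_\sigma$ its orthogonal complement. We require $u(t)\in L^2_\sigma$, which includes the impermeability of $\p\Omega$. If $\rho$ is bounded and bounded away from zero and $m\in L^2$, we denote by $\mathbb P_\rho m$ the only $u\in L^2_\sigma$ such that $\rho u-m\in\mc G$.

Our aim is to solve \eqref{eq:E} on a time interval which does not depend on the gradient of the density, and to identify the limit when this gradient concentrates on a hypersurface.

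\subsection{Review of the well-posedness theory}

Local existence for \eqref{eq:E} is classical for smooth data \cite{BV}, and holds in Besov spaces embedded in $W^{1,\infty}$ \cite{D,DF}. The striated solutions of \cite{F12} also have Lipschitz density and velocity. In these results the lower bound on the lifespan degenerates when the Lipschitz norms of the data grow. Finite time blow-up of smooth planar solutions has recently been announced in \cite{BU}.

For $d=2$ and $G=0$, Fanelli \cite{F25} showed that one direction of differentiation governs the continuation of solutions. The quantities $X=\nabla^\perp\rho$ and $\eta=\curl(\rho u)$ satisfy
\begin{equation}\label{eq:Xeta}
(\p_t+u\cdot\nabla)X=\p_Xu\,,\qquad\qquad(\p_t+u\cdot\nabla)\eta=\p_Xu\cdot u\,,
\end{equation}
and a subcritical solution persists as long as $\p_Xu\in L^1_t(L^\infty)$. See \cite{Pan} for a related use of $\eta$. In \cite{FY}, solutions with $L^p$ vorticity and Lipschitz density are obtained under the assumption that this bound holds uniformly along a sequence of smooth solutions. Finding rough data which satisfy the assumption is left open there.

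\subsection{Motivations: the sharp interface limit}

In the \emph{two-fluid problem}, a hypersurface $\Sigma_t$ separates two regions $\Omega_\pm(t)$ of constant densities $\rho_\pm$. The Euler equations hold in each region. On $\Sigma_t$ the pressure is continuous, and the normal velocity of each fluid equals that of $\Sigma_t$. This is the basic model for internal waves and for the Rayleigh--Taylor and Kelvin--Helmholtz instabilities. It is locally solvable for analytic data \cite{SSBF,SS} and ill-posed in classes of finite smoothness \cite{Ebin,KL}.

In a stratified fluid, the interface stands for a layer of small thickness $\veps$ in which $\rho$ varies continuously. The question is whether the corresponding solutions of \eqref{eq:E} exist long enough, and converge to the two-fluid solution as $\veps\to0$. Compactness would not suffice to answer it, since even a flat interface can give rise to infinitely many admissible weak solutions \cite{GKS}.

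With a density jump, the limit is known for travelling waves \cite{James} and for linear normal modes \cite{DLS}. It is also known for the hydrostatic equations regularised by a thickness diffusivity \cite{ABD}.

For constant density, the question is that of approximating a vortex sheet. In the plane and for analytic data, this was done for layers of uniform vorticity in \cite{BP} and for smooth layers in \cite{CLS,EFM}. The closest work to ours is \cite{EFM}, by Enciso, Fern\'andez and Meyer. They observed that analyticity is needed along the sheet only, and that the layers may be stacked almost arbitrarily in the normal direction. These papers rest on the transport of vorticity and on the Biot--Savart law. When $\rho_+\neq\rho_-$, the vorticity has the source $\rho^{-2}\nabla\rho\wedge\nabla\Pi$. Its first factor tends to a measure on the interface, and its second factor solves an elliptic equation whose coefficient becomes discontinuous there.

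To our knowledge, the limit has remained open for the nonlinear evolution \eqref{eq:E} with $\rho_+\neq\rho_-$, in every dimension.

\subsection{Main results}

Let $\Sigma\subset\Omega$ be a compact real-analytic hypersurface without boundary, with unit normal field $n$. Fix a real-analytic diffeomorphism $\iota$ from $\Sigma\times\,]-7,7[$ onto an open subset of $\Omega$, with $\iota(x,0)=x$. One may take $\iota(x,b)=x+c\,b\,n(x)$ with $c$ small. We use $(x,b)$ as coordinates in this tube. We call the sets $\Sigma^b=\Sigma\times\{b\}$ \emph{leaves}, and we put $N_a=\Sigma\times[-a,a]$.

Let $(Z_i)$ be the family of vector fields $n_k\p_l-n_l\p_k$, $k<l$, on $\Sigma$. They are analytic, span $T\Sigma$ and preserve the surface measure $\dd x$. We extend them to the tube independently of $b$. For a word $I=(i_1,\dots,i_q)$ we set $|I|=q$ and $Z^I=Z_{i_1}\cdots Z_{i_q}$.

\paragraph{Basic assumptions.}
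Let $K\geq1$. A pair $(\rho_0,m_0)$ is a \emph{$K$-layered datum} if it satisfies the following conditions.
\begin{itemize}
\item[\bf(A1)] The function $\rho_0$ is measurable, $K^{-1}\leq\rho_0\leq K$, it depends only on $b$ in the tube, and it is locally constant outside $N_{1/2}$.
\item[\bf(A2)] The vector field $m_0$ is curl-free outside $N_{1/2}$, and $\|m_0\|_{L^2(\Omega)}\leq K$.
\item[\bf(A3)] For every word $I$, the Cartesian components of $m_0$ satisfy
\[
\|Z^Im_0\|_{L^\infty(N_5)}\leq K^{|I|+1}\,|I|!\,.
\]
\end{itemize}
The associated initial velocity is $\mathbb P_{\rho_0}m_0$. It equals $u_0$ whenever $m_0=\rho_0u_0$ with $u_0\in L^2_\sigma$. No regularity in $b$ is assumed.

The datum is \emph{regular} if, in addition, $\rho_0$ is smooth and for every $k$ there is $C_k$ such that $\|Z^I\p_b^km_0\|_{L^\infty(N_5)}\leq C_kK^{|I|}|I|!$ for all $I$. None of our bounds involves the constants $C_k$.

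A solution of \eqref{eq:E} is \emph{classical} if $\rho$ and $u$ are $\mc C^1$ in time with values in $\mc C^\infty(\Omega)$. It is \emph{weak} if $\rho\in L^\infty$, $u\in\mc C([0,T];L^2_\sigma)$ and the conservative form of \eqref{eq:E} holds in the sense of distributions.

\paragraph{Statement of the main results.}
Consider a two-fluid datum. That is, $\Omega\setminus\Sigma$ is the disjoint union of two open sets $\Omega_\pm$, given in the tube by $\pm b>0$. The density $\rho_0$ equals a constant $\rho_\pm>0$ in $\Omega_\pm$. The velocity $u_0\in L^2_\sigma$ has curl-free restrictions $u_\pm$ to $\Omega_\pm$, which extend analytically across $\Sigma$. We choose the tube so thin that both extensions are analytic near $N_5$.

Take smooth functions $R>0$ and $H$ with $(R,H)=(\rho_-,0)$ on $]-\infty,-1]$ and $(R,H)=(\rho_+,1)$ on $[1,+\infty[$. In the tube, replace $(\rho_0,\rho_0u_0)$ by
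\begin{equation}\label{eq:example}
\rho_0^\veps=R(b/\veps)\,,\qquad m_0^\veps=\rho_0^\veps\,\Big(H(b/\veps)\,u_++\big(1-H(b/\veps)\big)\,u_-\Big)\,.
\end{equation}
These data are regular and $K$-layered, with $K$ independent of $\veps$. The next theorem applies to them, and to any other internal structure of the layer allowed by (A1)--(A3).

\begin{thm}\label{th:limit}
Let $(\rho_0,u_0)$ be a two-fluid datum. For $0<\veps<1/2$, let $(\rho_0^\veps,m_0^\veps)$ be regular $K$-layered data which coincide with $(\rho_0,\rho_0u_0)$ outside $N_\veps$. Then there exist $T>0$ and $C>0$, independent of $\veps$, with the following properties.
\begin{enumerate}[(i)]
\item System \eqref{eq:E} has a classical solution $(\rho^\veps,u^\veps)$ on $[0,T]$ with initial value $(\rho_0^\veps,\mathbb P_{\rho_0^\veps}m_0^\veps)$.
\item The two-fluid problem has a solution $(\Sigma_t,\rho,u)$ on $[0,T]$ with initial value $(\Sigma,\rho_0,u_0)$. The interface is analytic. The velocity is irrotational on each side, and Lipschitz up to the interface. This solution does not depend on the approximating family.
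\item For $t\in[0,T]$, the supports of $\nabla\rho^\veps(t)$ and $\curl u^\veps(t)$ lie within distance $C\veps$ of $\Sigma_t$, and
\[
\|\rho^\veps(t)-\rho(t)\|_{L^1}+\|u^\veps(t)-u(t)\|_{L^2}^2\leq C\,\veps\,.
\]
\end{enumerate}
\end{thm}

We deduce this from a result on general layered data. For two such data which coincide outside $N_4$, set
\[
\dist=\|\rho_0-\rho_0'\|_{L^1}+\sup_I\frac{\|Z^I(m_0-m_0')\|_{L^1(N_4)}}{(2K)^{|I|}\,|I|!}\,.
\]

\begin{thm}\label{th:layered}
For each $K\geq1$ there exist $T>0$ and $C>0$ such that every $K$-layered datum gives rise to a weak solution $(\rho,u)$ of \eqref{eq:E} on $[0,T]$, with the following properties.
\begin{enumerate}[(i)]
\item There is a function $\zeta(t)$ supported in $N_3$, with $\zeta(0)=0$, such that the maps $\Psi_t(x,b)=(x,b+\zeta(t,x,b))$ are uniformly bi-Lipschitz and $\rho(t)\circ\Psi_t=\rho_0$. For all $I$,
\[
\|Z^I\zeta(t)\|_{W^{1,\infty}}+\|Z^I(u(t)\circ\Psi_t)\|_{L^\infty(N_4)}\leq C^{|I|+1}|I|!\,.
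\]
Moreover $|\nabla\Pi|\leq C$ in $\Psi_t(N_2)$.
\item If two data coincide outside $N_4$, their solutions satisfy
\[
\|\zeta(t)-\zeta'(t)\|_{L^\infty}+\|u(t)\circ\Psi_t-u'(t)\circ\Psi_t'\|^2_{L^2(\Omega)}\leq C\,\dist\,.
\]
\item If the datum is regular, the solution is classical on the whole of $[0,T]$, and for $|b|\leq2$
\begin{equation}\label{eq:leaf}
\sup_{\Psi_t(\Sigma^b)}|\nabla u(t)|\leq C\,\Big(1+|\p_b\rho_0(b)|+\sup_{\Sigma^b}|\curl m_0|\Big)\,.
\end{equation}
\item In general, $(\rho,u)$ is the limit of classical solutions, in the sense that the differences tend to $0$ in $\mc C([0,T];L^2)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{th:layered} covers any number of interfaces, even a dense set of them, and data oscillating in $b$ with amplitude of order one. The stratification need not be stable. For constant density, Theorem \ref{th:limit} is a desingularisation of vortex sheets as in \cite{BP,CLS,EFM}, and we do not claim that case as new.
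\end{rmk}

\begin{rmk}
The results are local in time and exclude vacuum. Some analyticity along the interface is unavoidable, in view of \cite{Ebin,KL}. We do not assert uniqueness among all weak solutions, which fails by \cite{GKS}. The power of $\veps$ in Theorem \ref{th:limit} cannot be improved, as \eqref{eq:example} shows at $t=0$.
\end{rmk}

\begin{rmk}
Let $\Omega=\R^2$, $G=0$, and let $\rho_0$ be Lipschitz. The approximations in (iv) are obtained by mollifying in $b$. They obey the bounds of (i), so that $\|\p_Xu\|_{L^\infty}\leq C\|\nabla\rho_0\|_{L^\infty}$ uniformly along them. This provides the examples asked for in \cite{FY}, though not a characterisation. For instance, take $u_0=\nabla^\perp\big(f(b)g(x)\big)$, with $g$ analytic and $f\in W^{2,p}$ supported in $]-1/2,1/2[$. Its vorticity is in $L^p$, and may be unbounded where $\nabla\rho_0\neq0$.
\end{rmk}

\subsection{Ideas of the proof}

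We start from the two ideas of \cite{F25}. In any dimension, view $\rho u$ as a $1$-form and set $\eta=\dd(\rho u)$. By \eqref{eq:E}, we have $(\p_t+\Lie_u)(\rho u)=-\dd\Pi+\rho\,\dd(\frac12|u|^2-G)$. Hence the second equation of \eqref{eq:Xeta} becomes
\begin{equation}\label{eq:eta}
(\p_t+\Lie_u)\,\eta=\dd\rho\wedge\dd\Big(\tfrac12|u|^2-G\Big)\,.
\end{equation}
The pressure is absent, and the source differentiates $u$ only along the level sets of $\rho$. In \cite{F25,FY} a bound on such derivatives is a hypothesis. Here we obtain it from a closed system for the level sets and for the momentum modulo gradients, in which only such derivatives are lost.

Neighbouring leaves may slide over each other, so the particle flow need not be continuous. We therefore follow the leaves rather than the particles. These are the isopycnal coordinates of oceanography, used for instance in \cite{ABD}.

The velocity is recovered from the momentum through an elliptic equation whose coefficients are only measurable in $b$. As for laminated materials \cite{CKV}, the tangential gradient and the normal flux have one more derivative in $b$ than the full gradient. This gives an estimate without loss in a suitable algebra, and the abstract Cauchy--Kovalevskaya theorem then applies. The solution operator is symmetric, so the estimate also holds in the dual norm. That norm is dominated by the $L^1$ norm, which yields the rate $\veps$.

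Finally, the equation for $\eta$ is used twice. It shows that the flow stays irrotational away from the layer, so the system can be localised near $\Sigma$ whatever the topology. It also gives the bound \eqref{eq:leaf} on the transversal derivative.

\subsection*{Organisation of the paper}

Section \ref{s:tools} contains the function spaces and the elliptic estimate. In Section \ref{s:system} we solve the straightened system and prove its stability. Section \ref{s:regular} deals with regular data. The two theorems are proved in Section \ref{s:end}.

\subsection*{Notation}

We write $e$ for the Euclidean metric and $y^1,\dots,y^d$ for the Cartesian coordinates. We identify $m_0$ with the $1$-form $\sum m_0^k\,\dd y^k$. For a vector field $v$, the symbols $\Lie_v$ and $i_v$ denote the Lie derivative and the interior product, $\p_vf=\dd f(v)$, and $v^b=\dd b(v)$. A product of tensors may include contractions. Constants depend on $\Omega$, $\iota$, $G$ and $K$, unless we say otherwise.

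\section{Tools}\label{s:tools}

\subsection{Tangentially analytic tensor fields}

For $a=1,\dots,4$, fix a smooth function $\kappa_a(b)\in[0,1]$ which equals $1$ near $[-a,a]$ and is supported in $]-a-1,a+1[$. We extend it by zero to $\Omega$, and we put $N=N_4$. Let $\mu$ be a smooth positive measure on $\Omega$, equal to $\dd x\,\dd b$ on $N_5$ and to $\dd y$ outside $N_6$.

Let $\theta^i$ be the $1$-form associated with $Z_i$ by the metric of $\Sigma$, extended independently of $b$. Then $\sum_iZ_i\otimes\theta^i$ is the identity of $T\Sigma$. Therefore, in $N_5$,
\begin{equation}\label{eq:frame}
\dd f=\sum_i(Z_if)\,\theta^i+(\p_bf)\,\dd b\,,\qquad\quad{\rm div}_\mu W=\sum_iZ_i\big(\theta^i(W)\big)+\p_bW^b\,.
\end{equation}

Let $\Lie_i$ be the Lie derivative along $\kappa_4Z_i$, and define $\Lie^I$ in the same way as $Z^I$. The flow of $\kappa_4Z_i$ preserves $\mu$, the space $\mc G$ of exact $1$-forms and every leaf. In particular, $\Lie_i$ commutes with $\dd$ and with multiplication by bounded functions of $b$. For tensor fields on $\Omega$, define
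\begin{align*}
\|f\|_E&=\sum_{|I|\leq2d}\|\Lie^If\|_{L^2(\Omega)}+\sum_{|I|\leq d}\|\Lie^If\|_{L^\infty(N)}\,,\\
\|f\|_{\mc A}&=\|\mathbf 1_Nf\|_E+\sum_{|I|\leq2d}\|\Lie^If\|_{L^\infty(\Omega\setminus N)}\,,\\
\|f\|_{E'}&=\sup\Big\{\Big|\int_\Omega\langle f,\varphi\rangle\,\dd\mu\Big|\;:\;\|\varphi\|_E\leq1\Big\}\,.
\end{align*}
The last norm is used only for $f\in L^2$, and $\|f\|_{E'}\leq C\|f\|_{L^2}$. If $f$ is supported in $N$, then $\|f\|_{\mc A}=\|f\|_E$ and $\|f\|_{E'}\leq C\|f\|_{L^1}$. For $\mc Y\in\{E,\mc A,E'\}$ and $0<r\leq1$, we set
\[
\|f\|_{\mc Y,r}=\sum_{q\geq0}\frac{r^q}{q!}\,\max_{|I|=q}\|\Lie^If\|_{\mc Y}\,.
\]

\begin{lemma}\label{l:spaces}
Let $\mc Y\in\{E,\mc A,E'\}$ and $0<r'<r\leq1$.
\begin{enumerate}[(i)]
\item With $C$ independent of $r$, one has $\|fg\|_{\mc Y}\leq C\|f\|_{\mc A}\|g\|_{\mc Y}$ and $\|fg\|_{\mc Y,r}\leq C\|f\|_{\mc A,r}\|g\|_{\mc Y,r}$.
\item One has $\|\Lie_if\|_{\mc Y,r'}\leq(r-r')^{-1}\|f\|_{\mc Y,r}$ and $\|f\|_{\mc Y,r'}-\|f\|_{\mc Y}\leq(r'/r)\|f\|_{\mc Y,r}$.
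\item Let $|f|\leq\Lambda$ on $\Omega$. Assume that, for $|b|\leq5$, the field $f$ extends holomorphically in $x$ to a fixed complex neighbourhood of $\Sigma$, with the same bound. Then $\|f\|_{\mc A,r}\leq C\Lambda$ for $r\leq r_*$, where $C$ and $r_*$ depend on the neighbourhood but not on $f$.
\item If $f$ is a function or a $1$-form supported in $N$, and $\|f\|_{E,r}<\infty$, then
\[
\int\sup_{\Sigma^b}|f|\,\dd b\leq C_r\,\|f\|_{E',r}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, $\Lie^I(fg)=\sum\Lie^{I'}f\,\Lie^{I''}g$, where the sum runs over the splittings of $I$ into two complementary subwords. If $|I|\leq2d$, one of these has length at most $d$, and the corresponding factor is bounded on $N$. This gives the first inequality of (i) for $E$ and $\mc A$, and by duality for $E'$. The second follows, since there are $\binom qk$ splittings with $|I|=q$ and $|I'|=k$.

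Both inequalities of (ii) hold because $\|f\|_{\mc Y,r}$ is a power series in $r$ with non-negative coefficients.

In an analytic chart of $\Sigma$, the operator $\Lie_i$ acts on components as a first order operator in $x$ alone. Its coefficients are analytic in $x$, uniformly in $b$. Cauchy's estimate on $q$ nested neighbourhoods gives $|\Lie^If|\leq C\Lambda(Cq)^q$ for $|I|=q$, which proves (iii).

For (iv), it suffices to consider functions, since we can contract a $1$-form with $Z_i$ and $\p_b$. The operator $P=(1-\sum Z_i^2)^d$ is self-adjoint, elliptic and invertible on $\Sigma$. If $g\in L^\infty_b(L^2_x)$ is supported in $N$, then $P^{-1}g\in L^\infty_b(H^{2d}_x)\subset E$. Writing $\int fg\,\dd\mu=\int Pf\,P^{-1}g\,\dd\mu$, we find $\|f\|_{L^1_b(L^2_x)}\leq C\|Pf\|_{E'}$. We apply this to $Z^If$ for $|I|\leq d-1$, and use $H^{d-1}(\Sigma)\subset L^\infty(\Sigma)$.
\end{proof}

\subsection{An elliptic estimate without loss}

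Let $A$ be a symmetric contravariant $2$-tensor such that, for some $c>0$,
\begin{equation}\label{eq:A}
A\geq c\,e^{-1}\qquad\mbox{and}\qquad\|A\|_{\mc A}\leq c^{-1}\,.
\end{equation}
Given a vector field $F\in L^2$, the Lax--Milgram theorem provides a unique $\mc S_AF=\dd\phi\in\mc G$ such that
\[
\int_\Omega\langle A\,\dd\phi+F,\dd\psi\rangle\,\dd\mu=0\qquad\mbox{for all }\ \dd\psi\in\mc G\,.
\]

\begin{prop}\label{p:ell}
There exist $C_0,\delta_0>0$, depending on $A$ only through $c$, with the following property. If $\|A\|_{\mc A,r}-\|A\|_{\mc A}\leq\delta_0$ and $\|F\|_{E,r}<\infty$, then
\[
\|\mc S_AF\|_{\mc Y,r}\leq2\,C_0\,\|F\|_{\mc Y,r}\qquad\mbox{for }\ \mc Y=E\ \mbox{ and }\ \mc Y=E'\,.
\]
\end{prop}

\begin{proof}
Put $\dd\phi=\mc S_AF$ and $W=A\,\dd\phi+F$. Difference quotients along the flows of the fields $\kappa_4Z_i$ give, by induction on $|I|$,
\begin{equation}\label{eq:diff}
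\Lie^I\dd\phi=\mc S_A\Big(\Lie^IF+\sum_{I'\neq\emptyset}\Lie^{I'}A\;\Lie^{I''}\dd\phi\Big)\,,
\end{equation}
as long as the terms in brackets belong to $L^2$.

\emph{Step 1: the bound in $E$.} Define
\[
\alpha_q=\sum_{|I|\leq q}\big(\|\Lie^I\dd\phi\|_{L^2}+\|\Lie^IW\|_{L^2}\big)\,,\qquad\gamma_q=\sum_{|I|\leq q}\|\Lie^I\dd\phi\|_{L^\infty(N)}\,,
\]
with the value $0$ for $q<0$. Let $|I|=q\leq2d$. In \eqref{eq:diff}, the factor $\Lie^{I'}A$ is bounded outside $N$, and also on $N$ if $|I'|\leq d$. Otherwise it belongs to $L^2(N)$, and $|I''|\leq q-d-1$. Hence
\begin{equation}\label{eq:alpha}
\alpha_q\leq C\big(\|F\|_E+\alpha_{q-1}+\gamma_{q-d-1}\big)\,,\qquad0\leq q\leq2d\,.
\end{equation}

Now let $|I|\leq q\leq d$, and let $f$ be one of the functions $Z^IZ_i\phi$ and $Z^IW^b$ on $N$. Since ${\rm div}_\mu W=0$, we have
\begin{equation}\label{eq:flux}
\p_bZ_i\phi=Z_i\p_b\phi\,,\qquad\qquad\p_bW^b=-\sum_iZ_i\big(\theta^i(W)\big)\,.
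\end{equation}
Thus $f$ and $\p_bf$ are bounded in $L^2_b(H^{d-1}_x)$ by $C\alpha_{q+d}$, and so $\|f\|_{L^\infty(N)}\leq C\alpha_{q+d}$. The remaining component of $\dd\phi$ is given by
\[
A(\dd b,\dd b)\,\p_b\phi=W^b-F^b-\sum_iA(\dd b,\theta^i)\,Z_i\phi\,.
\]
The coefficient on the left is bounded from below. Moreover, $A$ and $F$ have $d$ bounded tangential derivatives on $N$. Therefore
\begin{equation}\label{eq:gamma}
\gamma_q\leq C\big(\|F\|_E+\alpha_{q+d}\big)\,,\qquad0\leq q\leq d\,.
\end{equation}
Inserting \eqref{eq:gamma} in \eqref{eq:alpha} gives $\alpha_q\leq C(\|F\|_E+\alpha_{q-1})$. By induction, $\|\mc S_AF\|_E\leq C_0\|F\|_E$ for every $F\in E$.

\emph{Step 2: the bound in $E'$.} The expression $\int\langle\mc S_AF,F'\rangle\,\dd\mu=-\int A(\mc S_AF,\mc S_AF')\,\dd\mu$ is symmetric in $F$ and $F'$. So Step 1 gives $\|\mc S_AF\|_{E'}\leq C_0\|F\|_{E'}$.

\emph{Step 3: summation.} By \eqref{eq:diff} and Step 1, every $\Lie^I\dd\phi$ belongs to $E$. Let $s$ be a partial sum of the series defining $\|\dd\phi\|_{\mc Y,r}$. Formula \eqref{eq:diff} and Lemma \ref{l:spaces}(i) give
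\[
s\leq C_0\|F\|_{\mc Y,r}+C\,C_0\big(\|A\|_{\mc A,r}-\|A\|_{\mc A}\big)\,s\,.
\]
It remains to choose $\delta_0=(2CC_0)^{-1}$.
\end{proof}

\subsection{The abstract Cauchy--Kovalevskaya theorem}

We use Nirenberg's theorem in the form given by Nishida \cite{Nish}.

\begin{thm}\label{th:CK}
Let $(B_r)_{0<r\leq r_0}$ be Banach spaces with $B_r\subset B_{r'}$ and $\|\cdot\|_{r'}\leq\|\cdot\|_r$ for $r'<r$. Assume that, for all $0<r'<r\leq r_0$, a map $\mc F$ sends the ball $\{\|U\|_r<\delta\}$ into $B_{r'}$, and that on this ball
\[
\|\mc F(U)-\mc F(U')\|_{r'}\leq\frac{C_1}{r-r'}\,\|U-U'\|_r\,,\qquad\|\mc F(0)\|_{r'}\leq\frac{C_1}{r_0-r'}\,.
\]
Then there is $a>0$, depending only on $C_1$, $\delta$ and $r_0$, such that the problem $\p_tU=\mc F(U)$, $U(0)=0$ has a unique solution which, for each $r<r_0$, is $\mc C^1$ on $\{|t|<a(r_0-r)\}$ with values in $\{\|U\|_r<\delta\}$.
\end{thm}

\section{The straightened system and uniform bounds}\label{s:system}

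\subsection{The data}\label{ss:data}

We fix $r_*>0$ small, in particular so that Lemma \ref{l:spaces}(iii) applies to the analytic fields built below from $\iota$ and $G$. For a function $f$ we have $\Lie^If=\kappa_4^{|I|}Z^If$. Applying Lemma \ref{l:spaces} to $m_0=\sum m_0^k\,\dd y^k$, we see that $\|m_0\|_{E,r_*}$ is bounded uniformly over $K$-layered data. In the same way, two such data which coincide outside $N$ satisfy
\[
\dist_*:=\|\rho_0-\rho_0'\|_{L^1}+\|m_0-m_0'\|_{E',r_*}\leq C\,\dist\,.
\]

Let $\mc C_*$ be the class of pairs $(\rho_0,m_0)$ such that (A1) holds with $N_1$ in place of $N_{1/2}$, the form $m_0$ is closed outside $N_1$, and $\|m_0\|_{E,r_*}\leq K_*$. Here $K_*$ is a large constant.

The vector field $Y=\kappa_3\p_b$ commutes with every $\kappa_4Z_i$, and it vanishes near $\p N$. We say that an element of $\mc C_*$ is \emph{smooth} if $\rho_0\in\mc C^\infty$ and $\|\Lie_Y^km_0\|_{E,r_*}<\infty$ for all $k$. Regular $K$-layered data are smooth elements of $\mc C_*$.

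Let $(\rho_0,m_0)$ be any $K$-layered datum, and let $\vartheta_h$ be a standard mollifier supported in $[-h,h]$, with $h<1/2$. Define
\begin{equation}\label{eq:moll}
(\rho_{0,h},m_{0,h})=\int\vartheta_h(s)\,(e^{sY})^*(\rho_0,m_0)\,\dd s\,.
\end{equation}
This operation commutes with $\dd$ and with the $\Lie_i$, and changes nothing outside $N$. Hence, for $K_*$ large enough, these pairs are smooth elements of $\mc C_*$. Each $\Lie^I(m_{0,h}-m_0)$ tends to $0$ in $L^2$. By dominated convergence in the series, the distance $\dist_*$ between \eqref{eq:moll} and $(\rho_0,m_0)$ tends to $0$ with $h$.

Until Section \ref{s:end}, the datum is an arbitrary element of $\mc C_*$.

\subsection{The new unknowns}

The unknown is a pair $U=(\zeta,M)$, consisting of a function and a $1$-form, both supported in $N_3$. The first is the displacement of the leaves. The second is the change of momentum, modulo gradients. We set
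\[
\|U\|_{\mc Y,r}=\|\zeta\|_{\mc Y,r}+\|\dd\zeta\|_{\mc Y,r}+\|M\|_{\mc Y,r}\,,
\]
and we let $B_r$ be the Banach space corresponding to $\mc Y=E$.

If $\|U\|_{E,r}$ is small, the map $\Psi(x,b)=(x,b+\zeta)$, extended by the identity, is a bi-Lipschitz homeomorphism of $\Omega$. Write $\dd y=j\,\mu$. Then $\Psi^*\dd y=J\mu$, with $J=(1+\p_b\zeta)\,j\circ\Psi$. We define
\begin{equation}\label{eq:defs}
\begin{gathered}
A=\rho_0^{-1}J\,(\Psi^*e)^{-1}\,,\qquad\dd\phi=\mc S_A\big(A(m_0+M)\big)\,,\qquad m=m_0+M+\dd\phi\,,\\
W=A\,m\,,\qquad v=W/J\,,\qquad V=\dd\Psi(v)\,.
\end{gathered}
\end{equation}
We regard $V$ as a function with values in $\R^d$. The physical unknowns are
\[
\rho=\rho_0\circ\Psi^{-1}\qquad\mbox{and}\qquad u=V\circ\Psi^{-1}\,.
\]
By construction, $m=\rho_0\,V\cdot\dd\Psi=\Psi^*(\rho u)$. For $\nabla\psi\in\mc G$ we have $\int u\cdot\nabla\psi\,\dd y=\int\langle W,\dd(\psi\circ\Psi)\rangle\,\dd\mu=0$, so that $u\in L^2_\sigma$. For $U=0$ we recover $u=\mathbb P_{\rho_0}m_0$.

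Next, we split $V$ into the velocity $Q$ of the coordinates and a relative velocity $\lambda$:
\[
\mc F_1=\frac{\kappa_2\,W^b}{j\circ\Psi}\,,\qquad Q=\mc F_1\,(\p_b\iota)\circ\Psi\,,\qquad\lambda=v-\kappa_2\,v^b\,\p_b\,.
\]
Since $Q=\kappa_2v^b\,\dd\Psi(\p_b)$, we have
\begin{equation}\label{eq:split}
V=Q+\dd\Psi(\lambda)\,,\qquad\mbox{and}\qquad\lambda=\sum_i\theta^i(v)\,Z_i\quad\mbox{on }N_2\,.
\end{equation}
Finally, we put
\begin{gather*}
\mc B=V\cdot Q-\tfrac12|V|^2-G\circ\Psi\,,\qquad\mc N=\rho_0\,\big(V\cdot\dd Q-\p_\lambda V\cdot\dd\Psi-\dd(G\circ\Psi)\big)\,,\\
\mc F_2=\kappa_1\,\mc N+\rho_0\,\mc B\,\dd\kappa_1\,.
\end{gather*}
The \emph{straightened system} is
\begin{equation}\label{eq:S}
\p_tU=\mc F(U):=(\mc F_1,\mc F_2)\,,\qquad\qquad U(0)=0\,.
\end{equation}
We shall check in Subsection \ref{ss:back} that it implies \eqref{eq:E}.

\subsection{Existence on a uniform time interval}

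\begin{lemma}\label{l:F}
There exist $\delta,r_0,C_1>0$, the same for all data in $\mc C_*$, for which $\mc F$ satisfies the hypotheses of Theorem \ref{th:CK}. If $\mc F'$ corresponds to a second datum, equal to the first outside $N$, then for $U,U'$ in the ball of radius $\delta$ of $B_r$ and $r'<r\leq r_0$,
\begin{equation}\label{eq:weakLip}
\|\mc F(U)-\mc F'(U')\|_{E',r'}\leq\frac{C_1}{r-r'}\,\big(\|U-U'\|_{E',r}+\dist_*\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the coefficients.} Consider the fields $J^{\pm1}$, $(\Psi^*e)^{-1}$ and $\dd\Psi$, together with $f\circ\Psi$ and $\dd(f\circ\Psi)$ for $f\in\{1/j,\,\p_b\iota,\,G\}$. We call them \emph{geometric factors}. On $N$, each of them is an analytic function of $(x,b,\zeta,\dd\zeta)$ near $\zeta=0$, $\dd\zeta=0$. By Cauchy's estimates and Lemma \ref{l:spaces}(iii), it has an expansion
\begin{equation}\label{eq:series}
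\sum_{q\geq0}T_q\,(\zeta,\dd\zeta)^{\otimes q}\,,\qquad\qquad\|\mathbf 1_NT_q\|_{\mc A,r_*}\leq C^{q+1}\,.
\end{equation}
Let $\delta$ be small. By Lemma \ref{l:spaces}(i), the series is bounded in the norm $\|\cdot\|_{\mc A,r}$ on the ball of radius $\delta$. Telescoping each term shows that it is a Lipschitz function of $U$ for both norms $\|\cdot\|_{E,r}$ and $\|\cdot\|_{E',r}$.

Since $\Lie_i\rho_0=0$, we also have
\[
\|\rho_0^{\pm1}\|_{\mc A,r}\leq C\qquad\mbox{and}\qquad\|\rho_0^{\pm1}-(\rho_0')^{\pm1}\|_{E',r}\leq C\,\dist_*\,.
\]
Outside $N$ the tensor $A$ equals $\rho_0^{-1}j\,e^{-1}$, to which Lemma \ref{l:spaces}(iii) applies. So \eqref{eq:A} holds with a uniform $c$. By Lemma \ref{l:spaces}(ii),
\begin{equation}\label{eq:small}
\|A\|_{\mc A,r}-\|A\|_{\mc A}\leq C\,(r+\delta)\,.
\end{equation}
We choose $r_0\leq r_*$ and $\delta$ so that $C(r_0+\delta)\leq\delta_0/2$.

\emph{Step 2: the momentum.} Proposition \ref{p:ell} gives $\|m\|_{E,r}\leq C$. Put $\Delta=m_0+M-m_0'-M'$. Subtracting the two elliptic equations, we obtain
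\begin{equation}\label{eq:mdiff}
m-m'=\Delta+\mc S_A\big(A\,\Delta+(A-A')\,m'\big)\,.
\end{equation}
Here $A-A'$ is supported in $N$, and $\|\mathbf 1_Nm'\|_{\mc A,r}\leq C$. Therefore
\[
\|m-m'\|_{E',r}\leq C\big(\|U-U'\|_{E',r}+\dist_*\big)\,.
\]
If the two data are equal, we also get $\|m-m'\|_{E,r}\leq C\|U-U'\|_{E,r}$. By Step 1, the same three bounds hold for the restrictions to $N$ of $W$, $v$, $V$, $\mc F_1$, $Q$ and $\mc B$.

\emph{Step 3: the derivatives.} It remains to estimate $\dd\mc F_1$ and $\mc F_2$. Apart from geometric factors, the only derivatives they contain are $\dd W^b$ and $\kappa_1\p_\lambda V$, and they contain them linearly. By \eqref{eq:frame}, \eqref{eq:flux} and \eqref{eq:split}, on $N$ we have
\[
\dd W^b=\sum_i(Z_iW^b)\,\theta^i-\sum_iZ_i\big(\theta^i(W)\big)\,\dd b\,,\qquad\kappa_1\,\p_\lambda V=\kappa_1\sum_i\theta^i(v)\,Z_iV\,.
\]
So every term of $\dd\mc F_1$ and $\mc F_2$ is supported in $N_3$, and is a product of cut-offs, fixed analytic fields and quantities estimated in Steps 1 and 2. At most one factor carries a derivative $Z_i$. The conclusion follows from Lemma \ref{l:spaces}(i) and (ii).
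\end{proof}

Set $r_1=r_0/2$. By Theorem \ref{th:CK}, there is $T>0$ such that, for every datum in $\mc C_*$, system \eqref{eq:S} has a solution
\begin{equation}\label{eq:unif}
U\in\mc C^1([0,T];B_{r_1})\,,\qquad\|U\|_{E,r_1}<\delta\,,\qquad\|\p_tU\|_{E,r_1/2}\leq C\,.
\end{equation}

\subsection{Stability}

\begin{prop}\label{p:stab}
After decreasing $T$ uniformly in $\mc C_*$, the solutions associated with two data which coincide outside $N$ satisfy, on $[0,T]$,
\[
\|\zeta-\zeta'\|_{L^\infty}+\|V-V'\|^2_{L^2(\Omega)}\leq C\,\dist_*\,.
\]
\end{prop}

\begin{proof}
Let $\beta=12\,C_1$ and $D_r(t)=\|U(t)-U'(t)\|_{E',r}$. The quantity
\[
\Theta=\sup\Big\{D_r(t)\,(r_1-r-\beta t)^{1/2}\;:\;r>0\,,\ 0\leq t\leq T\,,\ r+\beta t<r_1\Big\}
\]
is finite by \eqref{eq:unif}. Fix such a pair $(r,t)$, and put $\ell(\tau)=r_1-r-\beta\tau\leq1$. We apply \eqref{eq:weakLip} at time $\tau$, with radii $r$ and $r+\ell(\tau)/2$. This gives
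\[
D_r(t)\leq C_1(\Theta+\dist_*)\int_0^t\big(\ell(\tau)/2\big)^{-3/2}\,\dd\tau\leq\frac{6\,C_1}{\beta}\,(\Theta+\dist_*)\,\ell(t)^{-1/2}\,.
\]
Hence $\Theta\leq\dist_*$. If $\beta T\leq r_1/4$, it follows that $D_{r_1/2}\leq C\dist_*$ on $[0,T]$.

By Lemma \ref{l:spaces}(iv), the differences of $\zeta$, $\dd\zeta$, $M$ and $m_0$ are $O(\dist_*)$ in $L^1_b(L^\infty_x)$. Integrating $\p_b(\zeta-\zeta')$ in $b$ gives the bound on $\zeta-\zeta'$. These differences, and that of $\rho_0$, are also bounded and supported in $N$. So they are $O(\dist_*^{1/2})$ in $L^2$. Since $m'$ is bounded on $N$ and $\mc S_A$ is bounded on $L^2$, formula \eqref{eq:mdiff} gives $\|m-m'\|_{L^2}\leq C\dist_*^{1/2}$. The bound on $V-V'$ then follows from \eqref{eq:defs}.
\end{proof}

\section{Regular data: the role of $\eta$}\label{s:regular}

In this section the datum is a smooth element of $\mc C_*$.

\subsection{Smoothness across the leaves}

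\begin{lemma}\label{l:smooth}
The time $T$ can be chosen, uniformly in $\mc C_*$, so that for smooth data $\zeta$, $M$ and $V$ belong to $\mc C^1([0,T];\mc C^\infty(\Omega))$.
\end{lemma}

\begin{proof}
Fix the datum and an integer $k$. For $\sigma>0$ and $\mc Y\in\{E,\mc A\}$, consider the norms
\[
\|f\|^*_{\mc Y,r}=\sum_{l\leq k}\frac{\sigma^l}{l!}\,\|\Lie_Y^lf\|_{\mc Y,r}\,.
\]
We claim that the first assertion of Lemma \ref{l:F} holds for these norms, with constants independent of $k$ and of the datum, once $\sigma$ is small enough depending on both. We check the three ingredients of its proof.

First, the product estimate and the estimate for $\Lie_if$ in Lemma \ref{l:spaces} keep their constants. This follows from the Leibniz rule and from $[\Lie_Y,\Lie_i]=0$.

Secondly, as $\sigma\to0$, the new norms of $m_0$, of $\rho_0^{\pm1}$, of the cut-offs and of the fixed analytic fields tend to the old ones. Moreover, $\|\mathbf 1_NT_q\|^*_{\mc A,r_*}\leq(1+C_k\sigma)\,C^{q+1}$ for all $q$. Indeed, the $b$-derivatives of the analytic function expanded in \eqref{eq:series} are holomorphic and bounded on one complex neighbourhood, independent of $k$.

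Thirdly, formula \eqref{eq:diff} remains true for words containing the letter $Y$, provided $Y$ acts on $A$ and $F$ as $\Lie_Y+\kappa_3'$. This is because ${\rm div}_\mu Y=\kappa_3'$. Using this operator in place of $\Lie_Y$ changes the new norms by a factor at most $1+C_k\sigma$. So \eqref{eq:small} holds with right-hand side $C(r+\delta)+o(1)$ as $\sigma\to0$, where $C$ is uniform and the subtracted term is still $\|A\|_{\mc A}$. Step 3 of the proof of Proposition \ref{p:ell} then gives $\|\mc S_AF\|^*_{E,r}\leq4C_0\|F\|^*_{E,r}$.

This proves the claim. We may thus choose $\delta$, $r_0$ and $C_1$ from the outset so that they serve for all these norms. Theorem \ref{th:CK} gives a solution in the new scale on the same interval $[0,T]$, and by uniqueness it is $U$.

The map $U\mapsto m$ is continuously differentiable in the new norms, by \eqref{eq:series} and \eqref{eq:mdiff}. The integer $k$ is arbitrary, and $Y=\p_b$ near $N_3$. Therefore $\zeta$, $M$ and $V$ have the stated regularity near $N_3$. Outside $N_3$, the field $V=u$ is divergence-free and curl-free, hence harmonic, and it is $\mc C^1$ in time with values in $L^2$.
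\end{proof}

\subsection{Back to the Euler equations}\label{ss:back}

\begin{prop}\label{p:Euler}
For smooth data, $(\rho,u)$ is a classical solution of \eqref{eq:E} on $[0,T]$. It is irrotational outside $\Psi_t(N_1)$, and the hypersurfaces $\Psi_t(\Sigma^b)$, $|b|\leq2$, move with the fluid.
\end{prop}

\begin{proof}
Write $D_t=\p_t+u\cdot\nabla$. The first equation of \eqref{eq:S} means that $\p_t\Psi=Q$. By \eqref{eq:split}, any function $f$ satisfies
\begin{equation}\label{eq:Dt}
(D_tf)\circ\Psi=(\p_t+\p_\lambda)(f\circ\Psi)\,.
\end{equation}
On $N_2$ the field $\lambda$ is tangent to the leaves, so these move with the fluid. Outside $N_1$ the function $\rho_0$ is locally constant. Hence $D_t\rho=0$.

Differentiating $m=\rho_0V\cdot\dd\Psi$ in time and using \eqref{eq:Dt}, we find
\begin{equation}\label{eq:pull}
\Psi^*\big(\rho\,(D_tu+\nabla G)\big)=\p_tm-\mc N=\mc F_2-\mc N+\p_t\dd\phi\,.
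\end{equation}
We must show that this form is exact.

Let $\widetilde\eta=\dd m=\Psi^*\eta$. On the open set $O=\Omega\setminus N_1$, where $\rho_0$ is locally constant, we have
\[
i_\lambda\widetilde\eta=\rho_0\big(\p_\lambda V\cdot\dd\Psi-\dd\Psi(\lambda)\cdot\dd V\big)\,.
\]
On the other hand, \eqref{eq:split} gives $\dd\mc B=V\cdot\dd Q-\dd\Psi(\lambda)\cdot\dd V-\dd(G\circ\Psi)$. Therefore, on $O$,
\begin{equation}\label{eq:outside}
\mc N=\dd(\rho_0\mc B)-i_\lambda\widetilde\eta\,,\qquad\qquad\mc F_2=\dd(\kappa_1\rho_0\mc B)-\kappa_1\,i_\lambda\widetilde\eta\,.
\end{equation}
Now $\p_t\widetilde\eta=\dd\mc F_2$ and $\dd\widetilde\eta=0$. By Cartan's formula,
\[
\p_t\widetilde\eta+\Lie_{\kappa_1\lambda}\,\widetilde\eta=0\qquad\mbox{on }O\,.
\]
The field $\kappa_1\lambda$ is smooth, compactly supported and tangent to the leaves, so its flow preserves $O$. Since $\widetilde\eta(0)=\dd m_0$ vanishes on $O$, so does $\widetilde\eta(t)$.

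By \eqref{eq:outside}, and because $\kappa_1=1$ near $N_1$, we get $\mc N-\mc F_2=\dd\big((1-\kappa_1)\rho_0\mc B\big)$ on the whole of $\Omega$. Thus \eqref{eq:pull} is the momentum equation, with $\Pi\circ\Psi=(1-\kappa_1)\rho_0\mc B-\p_t\phi$.
\end{proof}

\subsection{The transversal derivative}

\begin{prop}\label{p:leaf}
For smooth data, estimate \eqref{eq:leaf} holds and $|\nabla\Pi|\leq C$ in $\Psi_t(N_2)$, with constants uniform in $\mc C_*$.
\end{prop}

\begin{proof}
By \eqref{eq:unif} and Step 2 of the proof of Lemma \ref{l:F}, the functions $V$, $Z_iV$ and $\p_tV$ are uniformly bounded on $N$. By \eqref{eq:Dt}, the acceleration $D_tu$ is then bounded in $\Psi_t(N_2)$, and so is $\nabla\Pi$.

Fix $|b|\leq2$ and work on $\Psi_t(\Sigma^b)$, with unit normal $\nu$. On this hypersurface, $u$ and its tangential derivatives are $O(1)$. Moreover $\nabla\rho$ is normal, and $|\nabla\rho|\leq C|\p_b\rho_0|$. Put $s=\p_\nu u$ and $w=\p_\nu(\rho u)=\rho\,s+u\,\p_\nu\rho$. Then
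\[
\p_ku_l=\nu_ks_l+O(1)\,,\qquad\eta_{kl}=\nu_kw_l-\nu_lw_k+O(1)\,,\qquad\nu\cdot s=O(1)\,,
\]
where the last relation comes from $\div u=0$. These relations imply
\begin{equation}\label{eq:sw}
|\nabla u|+|s|+|w|\leq C\big(1+|\p_b\rho_0|+|\eta|\big)\,.
\end{equation}

The right-hand side of \eqref{eq:eta} involves only tangential derivatives of $\frac12|u|^2-G$, so it is $O(|\p_b\rho_0|)$. The zeroth order part of $\Lie_u\eta$ is
\[
\sum_p\big(\eta_{pl}\,\p_ku_p+\eta_{kp}\,\p_lu_p\big)=(\nu\cdot s)\,(\nu_kw_l-\nu_lw_k)+O(1+|s|+|w|)\,,
\]
since the two terms containing $s\cdot w$ cancel. Hence $|D_t\eta|\leq C(1+|\p_b\rho_0|+|\eta|)$. Particles stay on their leaf, and $\eta(0)=\dd m_0$. Gr\"onwall's lemma and \eqref{eq:sw} give \eqref{eq:leaf}.
\end{proof}

\section{Proof of Theorems \ref{th:layered} and \ref{th:limit}}\label{s:end}

\subsection{General layered data}

\begin{proof}[Proof of Theorem \ref{th:layered}]
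To a $K$-layered datum we associate the solution of \eqref{eq:S}, and the pair $(\rho,u)$ built from it. The bounds on $\zeta$ and $V$ in (i) follow from \eqref{eq:unif} and from Step 2 of the proof of Lemma \ref{l:F}. Assertion (ii) is Proposition \ref{p:stab}. Assertion (iii) follows from Propositions \ref{p:Euler} and \ref{p:leaf}.

Let $(\rho_h,u_h)$ be the classical solutions associated with the data \eqref{eq:moll}. By Proposition \ref{p:stab}, $\Psi_h\to\Psi$ uniformly and $V_h\to V$ in $\mc C([0,T];L^2)$. These maps are uniformly bi-Lipschitz, and equal the identity outside $N_3$. By density of continuous functions, $f\circ\Psi_h^{-1}-f\circ\Psi^{-1}$ tends to $0$ in $L^2$, uniformly in time and for $f$ in compact subsets of $L^2(N)$. We apply this to $\rho_0$ and to the family $V(t)$, and obtain (iv).

This convergence allows us to pass to the limit in the conservative form of \eqref{eq:E}. So $(\rho,u)$ is a weak solution, and $\nabla\Pi$ is the limit of $\nabla\Pi_h$ in the sense of distributions. The bound on the pressure gradient in Proposition \ref{p:leaf} is preserved.
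\end{proof}

\subsection{The sharp interface limit}

\begin{proof}[Proof of Theorem \ref{th:limit}]
Letting $\veps\to0$ in (A1)--(A3), we see that $(\rho_0,\rho_0u_0)$ is $K$-layered. Let $(\rho,u,\Psi)$ and $(\rho^\veps,u^\veps,\Psi^\veps)$ be given by Theorem \ref{th:layered}. This proves (i). Note that $(\rho,u,\Psi)$ is defined without reference to the approximating family.

The data differ only in $N_\veps$, whose measure is $O(\veps)$. Hence $\dist\leq C\veps$, and
\begin{equation}\label{eq:rate}
\|\zeta^\veps-\zeta\|_{L^\infty}+\|V^\veps-V\|_{L^2}^2\leq C\,\veps\,.
\end{equation}
As in the previous proof, it follows that $u^\veps\to u$ in $\mc C([0,T];L^2)$.

Set $\Sigma_t=\Psi_t(\Sigma)$ and $\Omega_\pm(t)=\Psi_t(\Omega_\pm)$. The gradient of $\rho^\veps$ is supported in $\Psi_t^\veps(N_\veps)$, a set which moves with the fluid. Outside this set, equation \eqref{eq:eta} has zero source and zero initial value. Together with Proposition \ref{p:Euler}, this shows that $\eta^\veps$, and thus $\curl u^\veps$, vanish there. By \eqref{eq:rate}, the set $\Psi_t^\veps(N_\veps)$ lies within $C\veps$ of $\Sigma_t$. This is the first part of (iii).

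Next we prove (ii). By \eqref{eq:leaf}, we have $|\nabla u^\veps|\leq C$ on $\Psi_t^\veps(N_2\setminus N_\veps)$. Interior estimates for harmonic functions give the same bound on $N\setminus\Psi_t^\veps(N_2)$. In the limit, $u$ is irrotational in $\Omega_\pm(t)$ and uniformly Lipschitz in $N\cap\Omega_\pm(t)$. Since $\rho=\rho_\pm$ in $\Omega_\pm(t)$, the Euler equations hold in each region. The pressure is continuous across $\Sigma_t$, because its gradient is bounded near $\Sigma_t$.

The functions $Q=\p_t\Psi$ and $Z_i\Psi$ are Lipschitz in space. Letting $b\to0^\pm$ in \eqref{eq:split}, we see that each trace of $u$ on $\Sigma_t$ differs from $\p_t\Psi$ by a tangent vector. This is the kinematic condition. Finally, Theorem \ref{th:layered}(i) gives
\[
\Big\|\Big(\sum_iZ_i^2\Big)^q\zeta(t,\cdot,0)\Big\|_{L^2(\Sigma)}\leq C^{q+1}(2q)!\qquad\mbox{for all }q\,.
\]
By the theorem of Kotake and Narasimhan \cite{KN}, such bounds on the iterates of an elliptic operator with analytic coefficients imply that $\zeta(t,\cdot,0)$ is analytic. Hence $\Sigma_t$ is analytic, and (ii) is proved.

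It remains to pass from \eqref{eq:rate} to the physical variables. Outside $N_{C\veps}$, the images of a point under $\Psi_t$ and $\Psi_t^\veps$ lie on the same side of $\Sigma_t$. So $\rho^\veps\circ\Psi^\veps=\rho\circ\Psi^\veps$ there, which gives $\|\rho^\veps-\rho\|_{L^1}\leq C\veps$. For the velocity, we write
\[
(u^\veps-u)\circ\Psi^\veps=(V^\veps-V)+(u\circ\Psi-u\circ\Psi^\veps)\,.
\]
The last term is bounded and supported in $N_3$. It is $O(\veps)$ outside $N_{C\veps}$, by the Lipschitz bound on each side. Together with \eqref{eq:rate}, this yields $\|u^\veps-u\|_{L^2}^2\leq C\veps$ and completes the proof.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{ABD} M. Adim, R. Bianchini, V. Duch\^ene: {\it Relaxing the sharp density stratification and columnar motion assumptions in layered shallow water systems}. C. R. Math. Acad. Sci. Paris, {\bf 362} (2024).

\bibitem{BV} H. Beir\~ao da Veiga, A. Valli: {\it Existence of $C^\infty$ solutions of the Euler equations for non-homogeneous fluids}. Comm. Partial Differential Equations, {\bf 5} (1980), 95-107.

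\bibitem{BP} D. Benedetto, M. Pulvirenti: {\it From vortex layers to vortex sheets}. SIAM J. Appl. Math., {\bf 52} (1992), 1041-1056.

\bibitem{CLS} R. E. Caflisch, M. C. Lombardo, M. Sammartino: {\it Vortex layers of small thickness}. Comm. Pure Appl. Math., {\bf 73} (2020), 2104-2179.

\bibitem{CKV} M. Chipot, D. Kinderlehrer, G. Vergara-Caffarelli: {\it Smoothness of linear laminates}. Arch. Ration. Mech. Anal., {\bf 96} (1986), 81-96.

\bibitem{D} R. Danchin: {\it On the well-posedness of the incompressible density-dependent Euler equations in the $L^p$ framework}. J. Differential Equations, {\bf 248} (2010), 2130-2170.

\bibitem{DF} R. Danchin, F. Fanelli: {\it The well-posedness issue for the density-dependent Euler equations in endpoint Besov spaces}. J. Math. Pures Appl. (9), {\bf 96} (2011), 253-278.

\bibitem{DLS} B. Desjardins, D. Lannes, J.-C. Saut: {\it Normal mode decomposition and dispersive and nonlinear mixing in stratified fluids}. Water Waves, {\bf 3} (2021), 153-192.

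\bibitem{Ebin} D. G. Ebin: {\it Ill-posedness of the Rayleigh-Taylor and Helmholtz problems for incompressible fluids}. Comm. Partial Differential Equations, {\bf 13} (1988), 1265-1295.

\bibitem{EFM} A. Enciso, A. J. Fern\'andez, D. Meyer: {\it Desingularization of vortex sheets for the 2D Euler equations}. Preprint (2025).

\bibitem{F12} F. Fanelli: {\it Conservation of geometric structures for non-homogeneous inviscid incompressible fluids}. Comm. Partial Differential Equations, {\bf 37} (2012), 1553-1595.

\bibitem{F25} F. Fanelli: {\it Geometric blow-up criteria for the non-homogeneous incompressible Euler equations in 2-D}. Preprint (2025).

\bibitem{FY} F. Fanelli: {\it Yudovich theory under geometric regularity for density-dependent incompressible fluids}. Preprint (2025), arXiv:2506.23365.

\bibitem{GKS} B. Gebhard, J. J. Kolumb\'an, L. Sz\'ekelyhidi Jr.: {\it A new approach to the Rayleigh-Taylor instability}. Arch. Ration. Mech. Anal., {\bf 241} (2021), 1243-1280.

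\bibitem{James} G. James: {\it Internal travelling waves in the limit of a discontinuously stratified fluid}. Arch. Ration. Mech. Anal., {\bf 160} (2001), 41-90.

\bibitem{KL} V. Kamotski, G. Lebeau: {\it On 2D Rayleigh-Taylor instabilities}. Asymptot. Anal., {\bf 42} (2005), 1-27.

\bibitem{KN} T. Kotake, M. S. Narasimhan: {\it Regularity theorems for fractional powers of a linear elliptic operator}. Bull. Soc. Math. France, {\bf 90} (1962), 449-471.

\bibitem{Nish} T. Nishida: {\it A note on a theorem of Nirenberg}. J. Differential Geom., {\bf 12} (1977), 629-633.

\bibitem{Pan} A. Pan: {\it Remarks on lifespan and continuation criteria of two dimensional incompressible fluid models}. Preprint (2026), arXiv:2604.15721.

\bibitem{SS} C. Sulem, P.-L. Sulem: {\it Finite time analyticity for the two- and three-dimensional Rayleigh-Taylor instability}. Trans. Amer. Math. Soc., {\bf 287} (1985), 127-160.

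\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos, U. Frisch: {\it Finite time analyticity for the two and three dimensional Kelvin-Helmholtz instability}. Comm. Math. Phys., {\bf 80} (1981), 485-516.

\bibitem{BU} {\it Finite-time blow-up of smooth solutions to the two-dimensional inhomogeneous incompressible Euler equations}. Preprint (2026), arXiv:2612.20340.

\end{thebibliography}
}

\end{document}
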